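\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global bifurcation from Kirchhoff vortices and rotating patches with two corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We continue globally all the branches of rotating patches that bifurcate from the ellipses. We prove that the first two-fold symmetric branch is not a loop, and that it leads to a limiting rotating patch with exactly two right-angle corners.
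\end{abstract}
\maketitle

\section{Introduction}

The vorticity $\omega$ of a planar ideal incompressible fluid obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
By Yudovich's theorem \cite{Y}, the characteristic function $\chi_D$ of a bounded open set generates a unique global solution, called a vortex patch. We say that $D$ is a \emph{V-state} with angular velocity $\Omega$ if, for a suitable constant, the relative stream function
\begin{equation}\label{Psi}
\Psi(z)=\psi_D(z)-\frac\Omega2|z|^2-\mathrm{const},\qquad \psi_D(z)\triangleq\frac1{2\pi}\int_D\log|z-q|\,dA(q),
\end{equation}
vanishes on $\partial D$. The field $\chi_D\nabla^\perp\Psi=\nabla^\perp(\chi_D\Psi)$ is then divergence free, so $\chi_{e^{i\Omega t}D}$ solves \eqref{euler}. Note that $\Delta\Psi=\chi_D-2\Omega$ and that $|\nabla\Psi|$ is the speed of the fluid in the rotating frame.

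Kirchhoff found that the domain $\mathcal E_Q$ enclosed by the ellipse $\{w+Q\overline w,\ |w|=1\}$ is a V-state with $\Omega=\frac{1-Q^2}4$. Branches of V-states emanating from the disc were computed by Deem and Zabusky \cite{DZ} and constructed locally in \cite{B,HMV}. Numerically they end at patches with right-angle corners \cite{O,WOZ}. Hassainia, Masmoudi and Wheeler \cite{HMW} continued them globally and conjectured that such corners do appear in the limit. Global branches of vortex pairs were obtained in \cite{GH}, and closed loops of doubly connected V-states in \cite{HR}. As for singular patches, Wang, Zhang and Zhou \cite{WZZ} showed that the only possible singularities of a Lipschitz V-state are right-angle corners. Recently Huang, Tong and Zheng \cite{HTZ} constructed $m$-fold V-states with corners for $m\ge12$, by a fixed point method which does not connect them to a branch.

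The secondary bifurcation from the ellipses was discovered numerically by Kamm \cite{K}. For $m\ge3$ let $Q_m\in(0,1)$ be the unique solution of
$$
1+Q^m=\frac{1-Q^2}{2}\,m .
$$
Hmidi and Mateu \cite{HM} proved that a local curve of V-states bifurcates from each $\mathcal E_{Q_m}$. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} obtained such curves with analytic boundaries. According to the computations in \cite{CW,LW}, the branch $m=4$ ends on one side at a lens with two corners, and on the other side at a dumbbell which pinches into two vortices. To our knowledge, nothing has been proved about these branches away from the ellipses.

In the following statement, convergence of V-states means that the angular velocities converge, the characteristic functions converge in $L^1$, and the boundaries converge in the Hausdorff distance. A \emph{corner} (resp. a \emph{cross}) is a point near which the boundary consists of two (resp. four) $C^1$ arcs meeting there at right angles.

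\begin{Theo}\label{main}
For every $m\ge3$, the local branch through $\mathcal E_{Q_m}$ extends to a continuous curve $s\in\RR\mapsto(\Omega_s,D_s)$ of simply connected V-states with analytic boundaries, normalized to have logarithmic capacity one. It has the following properties.
\begin{enumerate}
\item Either the curve is periodic, or $\min_{\partial D_s}|\nabla\Psi_s|\to0$ as $s\to\pm\infty$.
\item Let $m$ be even and suppose that the curve is not periodic. Then every sequence $|s_n|\to\infty$ has a subsequence along which either $|D_{s_n}|\to0$, or $D_{s_n}$ converges to a V-state whose boundary is analytic except at a finite, nonempty set of corners and crosses.
\item Let $m=4$. Then the curve is not periodic. For all $s>0$,
$$
D_s=\big\{x+iy:\ |x|<a_s,\ y^2<g_s(x^2)\big\},\qquad -1<g_s'<0<g_s''\quad\text{on }[0,a_s^2],
$$
so that $D_s$ is never an ellipse. Every sequence $s_n\to+\infty$ has a subsequence along which $D_{s_n}$ converges to a simply connected two-fold V-state with $0<\Omega<\frac12$. Its boundary is analytic except at exactly two points, where it has interior angle $\frac\pi2$.
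\end{enumerate}
\end{Theo}

\begin{rema}
Point (3) involves no alternative. It proves, for this half-branch, the analogue of the conjecture of \cite{HMW}. We know of no earlier proof that a bifurcating branch of V-states reaches a corner, nor of the existence of a V-state with exactly two corners.
\end{rema}

\begin{rema}
One expects both ends of every branch to be singular V-states, and the theorem falls short of this. For $m\ne4$ we do not exclude closed loops. We exclude the collapse $|D_{s_n}|\to0$ only for $m=4$, $s_n\to+\infty$, so the pinching of the dumbbell remains open. We do not prove that the limit in (3) is independent of the subsequence.
\end{rema}

Let us outline the proof. Point (1) follows the scheme of \cite{HMW}, which is based on conformal mappings and analytic bifurcation theory. In \cite{HMW} loops are ruled out by the monotonicity of $|z|$ along the boundary. This property persists for even $m$ and leads to (2), but it is shared by the ellipses and cannot prevent a return to them. We use instead the variables $X=x^2$, $Y=y^2$, in which centered ellipses become straight lines. To first order the branch $m=4$ bends the line into a parabola. The main step is a strong maximum principle: if the boundary of a V-state is a convex graph in these variables and has one flat point, then it is an ellipse. Strict convexity therefore propagates along a half-branch. It also yields a bound on the aspect ratio, which prevents collapse.

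\smallskip
\noindent{\bf Notation.} We identify $(x,y)$ with $z=x+iy$ and write the Euclidean scalar product with a dot. The unit circle is $\T=\{w=e^{i\theta}\}$, the open first quadrant is $\Pi$, and $B_r=\{|z|<r\}$. The exponent $\alpha\in(0,1)$ is fixed, and $T_n$ is the Chebyshev polynomial of degree $n$.

\section{Formulation of the problem}

Let $\mathcal A^k$ be the open subset of $C^{k+\alpha}(\T)$ formed by the injective, counterclockwise parametrizations with nonvanishing derivative. We set
\begin{gather*}
\mathcal H=\Big\{h\in C^{6+\alpha}(\T):\ h=\sum_{n\ge0}c_n\overline w^{\,n},\ c_n\in\RR\Big\},\qquad
\cX=\big\{\bx=(\kappa,h)\in\RR\times\mathcal H:\ c_1=0\big\},
\end{gather*}
and we let $\cY$ be the space of real, even, $2\pi$-periodic $C^{6+\alpha}$ functions of $\theta$, modulo constants. \emph{When $m$ is even we add the conditions that $h(-w)=-h(w)$ and that the elements of $\cY$ are $\pi$-periodic.} With $(Q,\bx)\in\RR\times\cX$ we associate
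$$
\Omega=\frac{1-Q^2}4+\kappa,\qquad \Phi(w)=w+Q\overline w+h(w).
$$
If $\Phi\in\mathcal A^6$, it extends by the argument principle to a conformal map from $\{|w|>1\}$ onto the exterior of a Jordan domain $D$ of capacity one. Classical estimates for univalent functions give
\begin{equation}\label{size}
|Q|<1,\qquad D\subset\{|z-c_0|\le2\},\qquad \operatorname{diam}D\ge2 .
\end{equation}
Define $\Psi$ by \eqref{Psi} and put
$$
\cO=\big\{(Q,\bx):\ \Phi\in\mathcal A^6,\ \nabla\Psi\ne0\text{ on }\partial D\big\},\qquad F(Q,\bx)=\Psi\circ\Phi\in\cY .
$$
The zeros of $F$ are V-states, for which we always choose the constant so that $\Psi=0$ on $\partial D$. In an ellipse with semi-axes $a,b$ one has
\begin{equation}\label{newton}
\psi_D=\frac{bx^2+ay^2}{2(a+b)}+\mathrm{const}.
\end{equation}
Taking $a=1+Q$ and $b=1-Q$, we find that $F(Q,0)=0$, and that the outer normal derivative on $\partial\mathcal E_Q$ is $\partial_n\Psi=\Omega|\Phi'|$.

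Our tool is the analytic global bifurcation theorem of Dancer and Buffoni--Toland \cite[Theorem 9.1.1]{BT}, with the compactness assumption in the form given in \cite{CSV}.

\begin{Theo}\label{BT}
Let $\cX,\cY$ be real Banach spaces, $J$ an open interval, and $\cO\subset J\times\cX$ an open set containing $J\times\{0\}$. Let $F:\cO\to\cY$ be real analytic with $F(\cdot,0)=0$. Assume that:
\begin{enumerate}
\item $\partial_\bx F$ is Fredholm of index zero at each zero of $F$;
\item the kernel of $\partial_\bx F(\lambda_0,0)$ is spanned by $\bx_0\neq0$, and $\partial_\lambda\partial_\bx F(\lambda_0,0)\bx_0$ is not in its range;
\item $\cO$ is exhausted by the interiors of closed bounded sets $K_j\subset\cO$ with $K_j\cap F^{-1}(0)$ compact.
\end{enumerate}
Then there is a continuous curve $\gamma:\RR\to F^{-1}(0)$ such that:
\begin{enumerate}
\item[(a)] for small $s$, $\gamma(s)=(\lambda_0+O(s),\,s\bx_0+O(s^2))$, and these points include all the zeros near $(\lambda_0,0)$ with $\bx\ne0$;
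\item[(b)] near each $s$, $\gamma$ is analytic after a homeomorphic change of parameter;
\item[(c)] either $\gamma$ is periodic, or $\gamma(s)$ leaves every compact subset of $\cO$ as $s\to\pm\infty$;
\item[(d)] for $s>0$ outside a discrete set, if $\gamma(s)=\gamma(s')$ with $0<s'<s$, then $s-s'$ is a period of $\gamma$.
\end{enumerate}
\end{Theo}

In \cite{BT} the parameter $\lambda$ is assumed to be nonconstant along the local curve. This can always be arranged by adding to $\lambda$ a linear functional of $\bx$, which affects neither the assumptions nor the conclusions above.

We can now give point (1) of Theorem \ref{main} in its precise form.

\begin{Theo}\label{global}
For each $m\ge3$, Theorem \ref{BT} applies to $F$ at $(Q_m,0)$. The resulting curve meets the Kirchhoff family $\{\bx=0\}$ only for a discrete set of values of $s$. Along it $0\le\Omega_s<\frac12$, $\Psi_s<0$ in $D_s$, and $\partial_n\Psi_s>0$ on $\partial D_s$. If it is not periodic, then $\min_{\partial D_s}|\nabla\Psi_s|\to0$ as $s\to\pm\infty$.
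\end{Theo}

The next two sections contain its proof.

\section{Regularity of the functional and compactness}

The use of the Cauchy operator and of free boundary regularity in this section is taken from \cite{HMW}.

\begin{prop}\label{reg}
The following properties hold.
\begin{enumerate}
\item The set $\cO$ is open and $F:\cO\to\cY$ is real analytic.
\item Suppose that, near some point, a V-state $D$ is one side of a $C^{1+\alpha}$ arc on which $\nabla\Psi\ne0$. Then this arc is analytic, and the restriction of $\Psi$ to either side extends analytically across it.
\item For each $j$, the zeros of $F$ with $|\Omega|+|c_0|\le j$ and $\min_{\partial D}|\nabla\Psi|\ge1/j$ form a compact subset of $\cO$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf(1)} The Cauchy--Pompeiu formula gives
\begin{equation}\label{cauchy}
4\,\partial_z\Psi(\Phi(w))=-2\Omega\,\overline{\Phi(w)}-\frac1{2\pi i}\int_\T\frac{\overline{\Phi(\tau)}-\overline{\Phi(w)}}{\Phi(\tau)-\Phi(w)}\,\Phi'(\tau)\,d\tau .
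\end{equation}
By \cite{LP}, for each $k\ge1$ the operator $f\mapsto\int_\T\frac{f(\tau)-f(w)}{\Phi(\tau)-\Phi(w)}\Phi'(\tau)d\tau$ is bounded on $C^{k+\alpha}$ and depends analytically on $\Phi\in\mathcal A^k$. Hence $(\Omega,\Phi)\mapsto\nabla\Psi\circ\Phi$ is analytic from $\RR\times\mathcal A^k$ to $C^{k+\alpha}$. Since $\partial_\theta F=(\nabla\Psi\circ\Phi)\cdot\partial_\theta\Phi$, and $\Psi$ inherits the symmetries of $D$, the claim follows.

{\bf(2)} By classical potential theory, $\Psi$ is $C^2$ up to the arc from each side. Kinderlehrer, Nirenberg and Spruck \cite{KNS} proved that a $C^1$ arc is analytic if it is the zero set of a $C^1$ function with nonzero gradient which, on each side, is $C^2$ up to the arc and solves an analytic elliptic equation. This applies to $\Psi$. On each side, $\Psi$ is a polynomial plus a harmonic function with analytic boundary values, so it extends by reflection.

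{\bf(3)} Take a sequence of such zeros and fix $\beta\in(\alpha,1)$. By \eqref{size} the domains $D_n$ are uniformly bounded, so $\nabla\Psi_n$ is bounded in $C^\beta_{loc}$. In a square of fixed size centered at any point of $\partial D_n$, the set $\{\Psi_n=0\}$ is therefore a single graph with bounded $C^{1+\beta}$ norm, and it coincides there with $\partial D_n$. It follows that the curves $\partial D_n$ satisfy a uniform chord-arc condition. The maps $\Phi_n$ are then bounded in some H\"older space \cite[Chapter 5]{P}.

The function $\log\Phi_n'$ is holomorphic in $\{|w|>1\}$ and vanishes at infinity. Since $\nabla\Psi_n$ is normal to $\partial D_n$,
\begin{equation}\label{RH}
\exp\big(i\Im\log\Phi_n'\big)=\pm\,\overline w\,\frac{\nabla\Psi_n\circ\Phi_n}{|\nabla\Psi_n\circ\Phi_n|}\qquad\text{on }\T .
\end{equation}
The Hilbert transform is bounded on H\"older spaces, so $\log\Phi_n'$ is bounded. Thus $\Phi_n$ is uniformly Lipschitz, and a second use of \eqref{RH} bounds $\log\Phi_n'$ in $C^\beta$. A subsequence of $(\Omega_n,\Phi_n)$ converges in $\RR\times C^{1+\alpha}$, and the limit of $\Phi_n$ lies in $\mathcal A^1$ by the chord-arc condition. Finally, convergence in $\mathcal A^k$ implies that of $\nabla\Psi_n\circ\Phi_n$ in $C^{k+\alpha}$ by \eqref{cauchy}, and hence convergence in $\mathcal A^{k+1}$ by \eqref{RH}. We iterate up to $k=6$.
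\end{proof}

Assumption (3) of Theorem \ref{BT} follows: take for $K_j$ the subset of $\cO$ where $|Q|\le1-1/j$, $\|\bx\|\le j$, $|\Phi(w)-\Phi(\tau)|\ge|w-\tau|/j$ and $\min_{\partial D}|\nabla\Psi|\ge1/j$.

\section{Study of the linearized operator}

We recover in our coordinates the dispersion relation of \cite{HM}. For a variation $h\in\mathcal H$ of $\Phi$, put
$$
\varrho=\Re\big(h\,\overline{w\Phi'}\big),
$$
so that $\varrho\,d\theta$ is the normal displacement times the element of length. At a zero of $F$, moving the point of evaluation, the domain and the angular velocity gives the differential of $\Psi\circ\Phi$ with respect to $(\Omega,\Phi)$:
\begin{equation}\label{lin}
\mathcal L(\dot\Omega,h)=\frac{\partial_n\Psi\circ\Phi}{|\Phi'|}\,\varrho+\frac1{2\pi}\int_0^{2\pi}\log|\Phi(w)-\Phi(e^{i\theta'})|\,\varrho(\theta')\,d\theta'-\frac{\dot\Omega}2|\Phi|^2 .
\end{equation}
The operator $\partial_\bx F$ is the restriction of $\mathcal L$ to the hyperplane $\cX$ of $\RR\times\mathcal H$.

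\begin{prop}\label{spec}
The operator $\partial_\bx F$ has the following properties. In the symmetric setting only even values of $n$ are considered.
\begin{enumerate}
\item It is Fredholm of index zero at each zero of $F$.
\item For $Q\in(0,1)$, $\partial_\bx F(Q,0)$ is invertible unless $Q=Q_n$ for some $n\ge3$. In that case its kernel is spanned by a vector $\bx_n$ for which
\begin{equation}\label{kernel}
\varrho-\cos n\theta\in\operatorname{span}\{1,\cos2\theta\}.
\end{equation}
\item The vector $\partial_Q\partial_\bx F(Q_n,0)\bx_n$ is not in the range of $\partial_\bx F(Q_n,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf(1)} By Proposition \ref{reg}, $\Phi$ and $\partial_n\Psi\circ\Phi$ are analytic. The map $h\mapsto\Re\big(h/(w\Phi')\big)=\varrho/|\Phi'|^2$ is an isomorphism from $\mathcal H$ onto the $C^{6+\alpha}$ functions with zero mean and the symmetries of $\cY$. Multiplication by a nonvanishing function, followed by the quotient by the constants, then gives an operator of index zero from $\mathcal H$ to $\cY$. The integral operator in \eqref{lin} gains one derivative and is compact. So $\mathcal L$ has index one, and its restriction to $\cX$ has index zero.

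{\bf(2)} For $\Phi=w+Q\overline w$ we have
$$
\log|\Phi(e^{i\theta})-\Phi(e^{i\theta'})|=-\sum_{n\ge1}\frac{\cos n(\theta-\theta')+Q^n\cos n(\theta+\theta')}n .
$$
Writing $\varrho=\sum\varrho_n\cos n\theta$, we obtain, modulo constants,
$$
\mathcal L(\dot\Omega,h)=\sum_{n\ge1}\mu_n(Q)\varrho_n\cos n\theta-Q\dot\Omega\cos2\theta,\qquad \mu_n(Q)=\frac{1-Q^2}4-\frac{1+Q^n}{2n}.
$$
The coefficients $\varrho_n$, $n\ge1$, are free and determine $h$, since $\varrho_0$ is fixed by $\int\varrho|\Phi'|^{-2}d\theta=0$. The sequence $\mu_n$ is strictly increasing and $\mu_2=-Q^2/2<0$. For $n\geq3$, $\mu_n$ vanishes exactly at $Q_n$. The kernel of $\mathcal L$ is thus spanned by the tangent $(-Q/2,\overline w)$ to the Kirchhoff family, for which $\varrho=\cos2\theta-Q$, and, if $Q=Q_n$, by one more vector with $\varrho=\cos n\theta+\varrho_0$. The first vector is not in $\cX$, and the claim follows.

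{\bf(3)} The elements of the range have no $\cos n\theta$ component. That component of $\partial_\bx F(Q,0)\bx_n$ is $\mu_n(Q)\varrho_n(Q)$, with $\varrho_n(Q_n)=1$. Its derivative at $Q_n$ is $-\frac12(Q_n+Q_n^{n-1})\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Propositions \ref{reg} and \ref{spec} provide the curve $\gamma$, with $\bx_0=\bx_m$. Given a closed linear subspace of $\RR\times\cX$, consider the values of $s$ for which $\gamma(s)$ lies in it. By (b) their accumulation points form an open and closed set. By (a), these values are therefore discrete both for the subspace $\{\bx=0\}$ and for the subspace of discs $\{Q=0,\ h\text{ constant}\}$.

By continuity $\partial_n\Psi_s>0$. Integration over $\partial D_s$ gives $\Omega_s<\frac12$, so $\Psi_s<0$ in $D_s$ by the maximum principle. A smooth simply connected V-state with $\Omega\le0$ is a disc \cite{GPSY}. Hence $\Omega_s>0$ off a discrete set, and $\Omega_s\ge0$ everywhere. From $\int_D\nabla\Psi=0=\int_D\nabla\psi_D$ we get $\Omega\int_Dz\,dA=0$. Every $D_s$ thus has its center of mass at the origin, and $|c_0|\le2$ by \eqref{size}. The last assertion now follows from (c) and Proposition \ref{reg}(3).
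\end{proof}

After a dilation, the V-states of \cite{HM} close to $\mathcal E_{Q_m}$ are zeros of $F$ close to $(Q_m,0)$, by Proposition \ref{reg}. By (a), used with and without the additional symmetry, $\gamma$ does extend their branch.

\section{Study of the limiting V-states}

From now on $m$ is even. The domains are symmetric with respect to both axes and contained in $B_2$. We write $a=\Phi(1)$ and $ib=\Phi(i)$; the arc $\Gamma=\partial D\cap\Pi$ corresponds to $0<\theta<\frac\pi2$. The functions
$$
X=(\Re\Phi)^2,\qquad Y=(\Im\Phi)^2,\qquad R=X+Y
$$
are even and $\pi$-periodic in $\theta$. We regard them as functions of $t=\cos2\theta$. As elements of $C^2([-1,1])$ they depend analytically on $\Phi\in C^{6+\alpha}$. We also introduce the angular derivative
$$
u\triangleq x\,\partial_y\Psi-y\,\partial_x\Psi=-2\Im(z\,\partial_z\Psi).
$$
The next lemma is the counterpart of the nodal property of \cite{HMW}.

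\begin{lemma}\label{mono}
For every $s\in\RR$ we have $R'>0$ on $[-1,1]$, and $u$ is positive and superharmonic in $\Pi$. Moreover, for an absolute constant $c>0$,
\begin{equation}\label{lower}
\max_{\partial D_s}|\nabla\Psi_s|\ge c\,\sup_{D_s}|xy|^3 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $R'\ge0$ and $R'\not\equiv0$ at some point of the curve. The function $u$ vanishes on $\partial\Pi$ and at infinity. In $\Pi$, $-\Delta u$ is the positive measure $\frac12dR$ carried by $\Gamma$. Hence, for $z\in\Pi$,
$$
u(z)=\frac1{8\pi}\int_\Gamma\log\Big(1+\frac{4\Im z^2\,\Im q^2}{|z^2-q^2|^2}\Big)dR(q)>0,\qquad\text{and}\qquad u\ge c\,xy\int_\Gamma xy\,dR\quad\text{on }\Gamma .
$$
If $\sigma$ denotes arclength, then $u\,d\sigma=\frac12|\nabla\Psi|\,dR$ on $\Gamma$, that is, $u\,|\Phi'|=|\nabla\Psi|\,R'\sin2\theta$. As $xy/\sin2\theta$ has a positive lower bound on $\Gamma$, we get $R'>0$ on $[-1,1]$. Integrating the lower bound for $u$ against $xy\,d\sigma$ gives $\max_\Gamma|\nabla\Psi|\ge2c\int_\Gamma(xy)^2d\sigma$. This implies \eqref{lower}, because $xy$ is $2$-Lipschitz along $\Gamma$, vanishes at its endpoints, and attains on $\Gamma$ its maximum over $\overline D$.

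The condition $R'>0$ is open and holds at $s=0$. By the above, it can first fail only at the unit disc, with some velocity $\Omega_*$. Suppose that this happens, and let $\Phi_j=w+h_j\to w$ be preceding points of the curve. The disc is a solution for every $\Omega$. By \eqref{lin}, the derivative in $h$ at the disc is Fredholm and multiplies $\varrho_n$ by $\frac12-\Omega_*-\frac1{2n}$. So a subsequence of $h_j/\|h_j\|$ converges to a nonzero element of its kernel, for which $\varrho$ is a multiple of $\cos n\theta=T_{n/2}(t)$. Since $R_j=1+2\|h_j\|\varrho+o(\|h_j\|)$ is monotone, $n=2$ and $\Omega_*=\frac14$.

The Crandall--Rabinowitz theorem \cite{CR}, with parameter $\Omega$, applies at this point. It shows that the nearby noncircular solutions form a single curve parametrized by $Q$, which must be the Kirchhoff family. Then $\gamma(s)$ belongs to this family for an interval of values of $s$, contrary to Theorem \ref{global}.
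\end{proof}

Point (2) of Theorem \ref{main} follows from Theorem \ref{global} and the next proposition. The idea of isolating a dominant harmonic quadratic at a singular point comes from the study of unstable free boundaries \cite{ASW,WZZ}. Here the sign of $u$ replaces any Lipschitz assumption on the limit.

\begin{prop}\label{limit}
Let $D_n$ be V-states of the curve with $\min_{\partial D_n}|\nabla\Psi_n|\to0$ and $\inf|D_n|>0$. Then a subsequence converges to a V-state $D$. The set of critical points of $\Psi$ on $\partial D$ is finite, nonempty and contained in the axes, and $\partial D$ is analytic elsewhere. Let $a=\lim a_n$. A critical point is a corner with interior angle $\frac\pi2$ if it equals $\pm a$, and a cross otherwise.
\end{prop}

\begin{proof}
$\bullet$ {\it Construction of the limit.} Along a subsequence, $\Omega_n\to\Omega\in[0,\frac12]$, $a_n\to a\ge1$, $b_n\to b$, and $\Psi_n\to\Psi$ in $C^1_{loc}$. The set
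$$
\mathcal N=\{\Psi=0\}\cap\{b\le|z|\le a\}
$$
meets each circle $|z|=r\in[b,a]$ and contains a critical point of $\Psi$. If $\Psi$ were radial, its gradient would vanish on $\{b\le|z|\le a\}$, even when $a=b$. This contradicts \eqref{lower}, whose right-hand side is bounded below because the areas are. So the nonnegative superharmonic function $u$ is positive in $\Pi$, and $\Psi$ is strictly increasing along each quarter circle in $\Pi$.

In particular $\{\Psi=0\}$ is a null set, $\partial D_n\to\mathcal N$ in the Hausdorff distance, and $\Psi>0$ on $\partial B_a\setminus\{\pm a\}$. Lemma \ref{mono} shows that $D_n=\{\Psi_n<0\}\cap B_{a_n}$. Therefore $\chi_{D_n}\to\chi_D$ in $L^1$, where
$$
D\triangleq\{\Psi<0\}\cap B_a .
$$
In $B_b$ the function $\Psi$ is subharmonic, nonpositive and nonconstant, hence negative. Thus $\partial D\subset\mathcal N$, and $D$ is a V-state.

Near a noncritical point of $\mathcal N$, the set $D$ coincides with $\{\Psi<0\}$. At the point $a$ this holds because then $\partial_x\Psi(a)>0$, while $\Psi\ge0$ on $\partial B_a$. Such points therefore belong to $\partial D$, which is analytic there by Proposition \ref{reg}(2). It remains to study a critical point $p\in\mathcal N$. Since $u>0$ in $\Pi$, we may assume by symmetry that $p\in\partial\Pi$.

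$\bullet$ {\it Expansion at a critical point.} Put
$$
A(r)=\frac1{4\pi}\int_{D\cap\{|q-p|>r\}}\frac{dA(q)}{(q-p)^2}.
$$
This number is real by symmetry, and $|A'(r)|\le\frac1{2r}$. We use $4\partial_z\psi_D(z)=\frac1\pi\int_D\frac{dA(q)}{z-q}$ and split the integral at $|q-p|=2r$. For $|\zeta|=r\to0$ this gives
\begin{equation}\label{exp}
\partial_z\Psi(p+\zeta)=-A(r)\zeta+O(r),\qquad \Psi(p+\zeta)=-A(r)\Re\zeta^2+O(r^2).
\end{equation}
Let $\Sigma$ be the open sector which agrees with $\Pi-p$ near $0$. If $p\ne0$ it is a half-plane, and we set $k=1$, $H=\Im(p\zeta)$. If $p=0$ we set $k=2$, $H=\Im\zeta^2$. In both cases $H$ is harmonic, positive in $\Sigma$ and zero on $\partial\Sigma$, and $u(p+\zeta)=2A(r)H(\zeta)+O(r^k)$. Hence, for some $c>0$,
$$
I(r)\triangleq r^{-2k-1}\int_{\Sigma\cap\partial B_r}u(p+\zeta)H(\zeta)\,d\sigma=c\,A(r)+O(1).
$$
The function $u(p+\cdot)$ lies above its harmonic replacement in $\Sigma\cap B_r$, and for the replacement the corresponding integral does not depend on the radius. So the positive function $I$ is nonincreasing for small $r$, and it is constant only if $u$ is harmonic.

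$\bullet$ {\it Proof that $A(r)\to+\infty$.} Otherwise $I(0^+)$ is finite and $A$ is bounded. For some $r_j\to0$, the functions $r_j^{-2}\Psi(p+r_j\zeta)$ converge in $C^1_{loc}$ to a function $\Psi_0$ with $\Psi_0(0)=0$ and $|\nabla\Psi_0|\le C|\zeta|$. The functions $r_j^{-k}u(p+r_j\zeta)$ converge to $u_0=V\Psi_0$, where $V=ip\cdot\nabla$ if $p\ne0$ and $V=i\zeta\cdot\nabla$ if $p=0$. The function $u_0$ is superharmonic in $\Sigma$ and its integral $I$ is a positive constant, so it is harmonic. It vanishes on $\partial\Sigma$ and is $O(|\zeta|^k)$. Thus $u_0=2\lambda H=-\lambda V(\Re\zeta^2)$ with $\lambda>0$, and
$$
\Psi_0=-\lambda\Re\zeta^2+P(\tau)\quad\text{in }\Sigma,\qquad \tau=\begin{cases}\zeta\cdot p/|p|,&p\ne0,\\ |\zeta|,&p=0,\end{cases}
$$
with $P(\tau)=O(\tau^2)$. Let $\Sigma'$ be $\Sigma\cap\{\tau<0\}$ if $p\neq0$, and $\Sigma$ if $p=0$. It is a coordinate quadrant, and $\zeta\mapsto p+r_j\zeta$ eventually maps each of its compact subsets into $B_a$. Therefore, in $\Sigma'$,
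$$
\Delta\Psi_0=1-2\Omega\ge0\ \text{ where }\Psi_0<0,\qquad \Delta\Psi_0=-2\Omega\le0\ \text{ where }\Psi_0>0 .
$$
As $\Delta\Psi_0$ depends only on $\tau$, the function $\Psi_0$ cannot change sign on a level line of $\tau$ in $\Sigma'$. It is strictly monotone on these lines, so it has no zero in $\Sigma'$. Then $\Delta\Psi_0$ is constant there, and $P=\frac{\tau^2}{2k}\Delta\Psi_0$. We obtain either $0<\Psi_0\le-\lambda\Re\zeta^2$ or $0>\Psi_0\ge-\lambda\Re\zeta^2$ throughout $\Sigma'$. Both are impossible, since $\Re\zeta^2$ changes sign in $\Sigma'$.

$\bullet$ {\it Conclusion.} By \eqref{exp}, $p$ is an isolated critical point, so $\mathcal N$ contains only finitely many. Moreover $\Psi(p+re^{i\phi})/(r^2A(r))\to-\cos2\phi$ in $C^1$ with respect to $\phi$. Near $p$ the zero set of $\Psi$ thus consists of four arcs. By the first formula in \eqref{exp} they are $C^1$ up to $p$, with diagonal tangents. The set $\{\Psi<0\}$ consists of the two horizontal sectors between them. Both lie in $D$ if $|p|<a$, and exactly one does if $p=a$. In particular $p\in\partial D$, so that $\partial D=\mathcal N$.
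\end{proof}

\section{Study of the branch $m=4$}

We call a V-state of the curve a \emph{lens} if
\begin{equation}\label{lens}
D=\{|x|<a,\ y^2<g(x^2)\},\qquad g\in C^2([0,a^2]),\quad g(a^2)=0,\quad -1<g'<0,\quad g''\ge0 .
\end{equation}
The lens is \emph{strict} if $g''>0$ on $[0,a^2]$. Since $\partial D$ is analytic and symmetric, $g$ is analytic on $[0,a^2]$. If $L$ is the affine function tangent to $g$ at some point, then $\{y^2<L(x^2)\}$ is an ellipse contained in $D$, with horizontal major axis.

\subsection{Rigidity at a flat point}

\begin{prop}\label{rigid}
A lens which is not strict is an ellipse.
\end{prop}

\begin{proof}
Suppose that $g''(X_0)=0$. Let $L$ be the tangent to $g$ at $X_0$, let $E=\{y^2<L(x^2)\}$, and let $p\in\overline\Pi$ be the corresponding contact point of $\partial E$ and $\partial D$. We assume that $D\ne E$ and seek a contradiction. The interior of $E$ will determine the sign of one derivative of $\Psi$ at $p$. We then use the classical device of subtracting an osculating solution and following the nodal sectors, and find that this sign is impossible in the exterior.

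After a dilation the foci of $E$ are $\pm2$. For some $\ell>0$, the map
$$
z=2\cosh\frac{\xi+\ell+i\eta}2
$$
sends the half-strip $S=\{\xi\ge0,\ 0\le\eta\le\pi\}$ conformally onto $\overline\Pi\setminus E$, and we identify these two sets. In this proof $t=\cos\eta$, so that
\begin{equation}\label{coord}
x^2=\big(\cosh(\xi+\ell)+1\big)(1+t),\qquad y^2=\big(\cosh(\xi+\ell)-1\big)(1-t).
\end{equation}
Write $p=(0,\eta_0)$ and $t_0=\cos\eta_0$. Set $k=3$ if $0<\eta_0<\pi$, and $k=5$ otherwise. The nonnegative function $g-L$ vanishes at $X_0$ to order at least three, and at least four if $X_0$ is an interior point. At the endpoints, $|t-t_0|$ is comparable to $|\eta-\eta_0|^2$. In all cases,
\begin{equation}\label{contact}
\operatorname{dist}(z,\partial D)=O(|\eta-\eta_0|^{k+1})\qquad\text{for }z\in\partial E .
\end{equation}
Define
$$
f=\Psi|_{\xi=0},\qquad \nu=\partial_\xi\Psi|_{\xi=0}.
$$
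As $\partial E\subset\overline D$, these are analytic, even, $2\pi$-periodic functions of $\eta$ by Proposition \ref{reg}(2). They are therefore analytic in $t\in[-1,1]$, and primes will denote derivatives in $t$. We have $f\le0$, $f\not\equiv0$, and $f=O(|\eta-\eta_0|^{k+1})$. In particular $f''(t_0)=0$.

$\bullet$ {\it Step 1: $\nu''(t_0)>0$.} Let $f=\sum f_n\cos n\eta$. In $E$, the function $\Psi$ is a multiple of $y^2-L(x^2)$ plus the harmonic function $\sum f_n\frac{\cosh n(\xi+\ell)}{\cosh n\ell}\cos n\eta$. By \eqref{coord}, $\nu$ equals $\sum n\tanh(n\ell)f_n\cos n\eta$ plus an affine function of $t$. The partial fraction expansion
$$
n\tanh(n\ell)=\frac2\ell\sum_{j\ge0}\frac{n^2}{n^2+\lambda_j^2},\qquad \lambda_j=\frac{(2j+1)\pi}{2\ell},
$$
then yields
$$
\nu=\text{affine}+\frac2\ell\sum_{j\ge0}\big(f-\lambda_j^2v_{\lambda_j}\big),\qquad v_\lambda=(\lambda^2-\partial_\eta^2)^{-1}f .
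$$
The series converges with all its derivatives, since $f_n$ decays exponentially. It suffices to prove that $v_\lambda''(t_0)<0$ for every $\lambda>0$. We have
$$
\lambda\sinh(\lambda\pi)\,v_\lambda=\cosh\lambda(\pi-\eta)\int_0^\eta f\cosh\lambda\eta'\,d\eta'+\cosh\lambda\eta\int_\eta^\pi f\cosh\lambda(\pi-\eta')\,d\eta' .
$$
Replacing $\eta$ by $\eta_0$ in the limits of integration produces an error $O(|\eta-\eta_0|^{k+2})=o(|t-t_0|^2)$. Hence
$$
v_\lambda=-C_1\cosh\lambda(\pi-\eta)-C_2\cosh\lambda\eta+o(|t-t_0|^2).
$$
The constants $C_1,C_2\ge0$ are not both zero, with $C_1=0$ if $t_0=1$ and $C_2=0$ if $t_0=-1$. For $t\in(-1,1]$,
$$
(\eta^2)''=\frac{2(\sin\eta-\eta\cos\eta)}{\sin^3\eta}>0,
$$
the value at $t=1$ being $\frac23$. Since $\cosh\lambda\eta$ is a power series in $\eta^2$ with positive coefficients, $(\cosh\lambda\eta)''>0$ on $(-1,1]$. By symmetry $(\cosh\lambda(\pi-\eta))''>0$ on $[-1,1)$. This proves the claim.

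$\bullet$ {\it Step 2: a comparison function.} Outside $E$ put
$$
M=\Omega\big[\cosh\ell-\cosh(\xi+\ell)+t(\cosh\xi-1)\big]+\beta_0\,\xi+\beta_1\,t\sinh\xi,\qquad W=\Psi-M .
$$
The function $M$ vanishes on $\partial E$, and $M+\frac\Omega2|z|^2$ is harmonic by \eqref{coord}. We choose $\beta_0,\beta_1$ so that $\partial_\xi M|_{\xi=0}=\nu(t_0)+\nu'(t_0)(t-t_0)$. Then
\begin{equation}\label{W}
\Delta W=\chi_D\ \text{ in }\CC\setminus\overline E,\qquad W=f\le0\ \text{ on }\partial E,\qquad W(p)=0,\quad\nabla W(p)=0 .
\end{equation}
The restriction of $W$ to $\CC\setminus D$ extends to a harmonic function $\widetilde W$ near $p$, which has the same value and gradient as $W$ on $\partial D$. By \eqref{contact} and Step 1, there is $\beta>0$ such that, on $\{\xi=0\}$,
$$
\widetilde W=O(|\eta-\eta_0|^{k+1}),\qquad \partial_\xi\widetilde W=k\beta(\eta-\eta_0)^{k-1}+O(|\eta-\eta_0|^k).
$$
Therefore $\widetilde W=\beta\Im\zeta^k+O(|\zeta|^{k+1})$, where $\zeta=\eta-\eta_0+i\xi$. Short segments issuing from $p$ into $\{\xi>0\}$ lie outside $D$. We thus find three segments $\sigma_1,\sigma_2,\sigma_3$ issuing from $p$ into the interior of $S$, in this angular order, on which $W$ is respectively positive, negative and positive, except at $p$. For $k=3$ take $\arg\zeta=\frac\pi6,\frac\pi2,\frac{5\pi}6$. For $\eta_0=0$ take $\arg\zeta=\frac\pi{10},\frac{3\pi}{10},\frac{9\pi}{20}$, and for $\eta_0=\pi$ their mirror images.

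$\bullet$ {\it Step 3: the set $S\cap\{W>0\}$ is connected.} Each of its components is unbounded. Indeed, reflecting a bounded component in the axes would give a bounded open set in which $W$ is positive and subharmonic, with zero boundary values. Expanding $\psi_D$ at infinity, we get
$$
W=d_1e^\xi t+d_0\,\xi+O(1),\qquad \partial_tW=d_1e^\xi+O(1)\qquad(\xi\to\infty).
$$
If $d_1=0$ and $d_0\le0$, then $W$ is bounded above. The maximum principle in a planar exterior domain and \eqref{W} give $W\le0$, contrary to Step 2. So for large fixed $\xi$, the function $W$ is either monotone in $t$ or positive. In both cases its positivity set on this cross-section is an interval. Any two components meet this interval when $\xi$ is large, so they coincide.

Consequently $\sigma_1$ and $\sigma_3$ can be joined by a polygonal path in $S\cap\{W>0\}$. After erasing loops, we obtain a Jordan curve in $S$ which follows $\sigma_1\cup\sigma_3$ near $p$, and on which $W>0$ except at $p$. Let $U$ be the domain it encloses. Then $U$ lies in the interior of $S$, contains an initial part of $\sigma_2$, and
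\begin{equation}\label{U}
W\ge0\ \text{ on }\partial U,\qquad \overline U\cap\{\xi=0\}=\{p\}.
\end{equation}

$\bullet$ {\it Step 4: $W\ge0$ in $U\cap\overline D$.} Consider the vector field
$$
Z=\partial_\xi-\vartheta(\xi)\,t\,\partial_t,\qquad \vartheta(\xi)=\coth\xi-\frac1\xi .
$$
We have $0\le\vartheta\le\tanh\frac\xi2$, because $\coth\xi-\tanh\frac\xi2=1/\sinh\xi$. By \eqref{coord},
\begin{align*}
Z(x^2)&=\big(\cosh(\xi+\ell)+1\big)\Big[(1+t)\tanh\frac{\xi+\ell}2-\vartheta t\Big]\ge0,\\
Z(y^2)&=\big(\cosh(\xi+\ell)-1\big)\Big[(1-t)\coth\frac{\xi+\ell}2+\vartheta t\Big]\ge0 .
\end{align*}
The function $\partial_x\Psi$ is harmonic in $D\cap\{x>0\}$ and nonnegative on the boundary of this set, since $g'<0$ and $\partial_n\Psi>0$. So it is nonnegative there, and likewise $\partial_y\Psi\ge0$ in $D\cap\{y>0\}$. It follows that $(Z-\frac1\xi)\Psi\ge0$ at the points of $\overline D$ interior to $S$.

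The operator $Z-\frac1\xi$ annihilates both $\xi$ and $t\sinh\xi$, which is the reason for the choice of $\vartheta$. A direct computation gives
$$
\Big(Z-\frac1\xi\Big)M=\Omega\Big[t\tanh\frac\xi2-\frac1\xi\int_0^\xi\tau\cosh(\tau+\ell)\,d\tau\Big]\le\Omega\Big[\tanh\frac\xi2-\frac\xi2\Big]\le0 .
$$
Hence $Z(W/\xi)\ge0$ at the points of $\overline D$ interior to $S$.

Suppose now that $W/\xi=-\delta<0$ at a point of $U\cap\overline D$. Follow the trajectory of $Z$ backwards from this point; its equation is $t\sinh\xi/\xi=\mathrm{const}$. Along it $x$ and $y$ do not increase. As long as it remains in $U$, it therefore remains in $\overline D$, and $W/\xi\le-\delta$ on it. By \eqref{U} it cannot leave $U$, and it tends to $p$ as $\xi\to0$. Thus $t-t_0=O(\xi^2)$, whence $\eta-\eta_0=O(\xi)$. Since $W$ is $C^1$, \eqref{W} gives $W=o(\xi)$ along the trajectory, a contradiction.

$\bullet$ {\it Conclusion.} The bounded open set $U\cap\{W<0\}$ is nonempty because it meets $\sigma_2$. By Step 4, $W$ is harmonic in this set. By \eqref{U}, $W$ vanishes on its boundary. This is absurd, so $D=E$.
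\end{proof}

\subsection{A bound on the aspect ratio}
Ellipses can be arbitrarily thin, but strict lenses cannot.

\begin{prop}\label{aspect}
There is an absolute constant $C$ such that $a\le Cb$ for every strict lens.
\end{prop}

\begin{proof}
Define $x_0>0$ by $g(x_0^2)=b^2/2$.

$\bullet$ {\it Estimate of $x_0/b$.} Dilate so that $x_0=1$. Let $L$ be the tangent to $g$ at $1$, and set $E=\{y^2<L(x^2)\}$ and $e=g-L$. By convexity the slope of $L$ lies in $[-b^2/2,0)$. So $b^2/4\le L\le g\le b^2$ on $[\frac12,\frac32]$, and there
\begin{equation}\label{thick}
\frac e{2b}\le\sqrt g-\sqrt L\le\frac eb .
\end{equation}
Fix the small absolute constant $d$ by $\frac1{12}\log\frac1{4d}=29$, and put $G=e(1+2d)+e(1-2d)>0$. The function $e$ is convex and nonnegative, with $e(1)=0$. Hence
\begin{equation}\label{conv}
e(1+v)+e(1-v)\le G\quad(0\le v\le2d),\qquad e(1+v)+e(1-v)\ge\frac{Gv}{2d}\quad\Big(2d\le v\le\frac12\Big).
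\end{equation}
For $j=0,\pm1$, let $p_j$ be the point of $\partial E\cap\Pi$ with $x^2=1+jd$, and consider
$$
\mathcal D=2\Psi(p_0)-\Psi(p_1)-\Psi(p_{-1}).
$$
Since $D\subset\{|y|<b\}$, we have $|\partial_y\psi_D|\le b$, and so $|\partial_y\Psi|\le2b$ in $D$. As $\Psi=0$ on $\partial D$, \eqref{thick} and \eqref{conv} give $\mathcal D\le2G$.

By \eqref{newton}, $\psi_E-\frac\Omega2|z|^2$ is affine in $x^2$ on $\partial E$, so only $\psi_{D\setminus E}$ contributes to $\mathcal D$. Grouping the four points $\pm q,\pm\overline q$, we obtain
$$
2\pi\mathcal D=\int_{\Pi\cap D\setminus E}K\,dA,\qquad K(q)=\log\frac{|N_q(1)|^2}{|N_q(1+d)N_q(1-d)|}=-\sum_{j=1}^2\log\Big|1-\frac{d^2}{(X_j-1)^2}\Big| .
$$
Here $X_1,X_2\in\CC$ are the roots of the quadratic polynomial
$$
N_q(X)=(p^2-q^2)(\overline p^2-q^2)=\big(X-L(X)-q^2\big)^2+4XL(X),\qquad p=\sqrt X+i\sqrt{L(X)}.
$$
We want a lower bound for $b$, so we may assume that $b$ is small compared with $d$. Let $q=x+iy\in\Pi\cap D$ and $v=x^2-1$. From $|L(X)|\le b^2(1+|X|)$ we get $|X_j-q^2|\le3b(1+|X_j|)$. As $y\le b$, it follows that
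$$
|X_j-x^2|\le Cb(1+x^2).
$$
If $|v|\ge2d$, then $X_j-1=v(1+\varepsilon_j)$ with $|\varepsilon_j|\le\frac1{20}$. The inequality $-\log|1-\zeta|\ge\Re\zeta-\frac12|\zeta|^2$ then gives $K\ge d^2/v^2$. If $|v|\le2d$, then $|N_q(1\pm d)|\le16d^2$ and $|N_q(1)|\ge v^2$, so $K\ge-4\log(4d/|v|)$.

We discard the positive contribution of $|v|>\frac12$, and note that $\frac13\le dx/dv\le1$ for $|v|\le\frac12$. With \eqref{thick} and \eqref{conv} we find
$$
4\pi G\ge2\pi\mathcal D\ge\frac1{6b}\int_{2d}^{1/2}\frac{d^2}{v^2}\,\frac{Gv}{2d}\,dv-\frac{8G}b\int_0^{2d}\log\frac{4d}v\,dv\ge\frac{Gd}b\Big(\frac1{12}\log\frac1{4d}-28\Big)=\frac{Gd}b .
$$
So $b$ has an absolute positive lower bound. Undoing the dilation, $x_0\le C_0b$.

$\bullet$ {\it Estimate of $a/b$.} Now dilate so that $b=1$. Since $g'>-1$, the domain $D$ contains $B_1$. The set $D_1=D\cap\{y^2>\frac12\}$ thus has area at least $\frac\pi2-1$, and it lies in $\{|x|\le C_0\}$. The rest of $D$ is a union of horizontal segments centered on the imaginary axis, so its potential is nondecreasing on the positive real axis. For a large absolute constant $\Lambda$ we therefore have
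$$
\psi_D(\Lambda)-\psi_D(0)\ge\frac{|D_1|}{2\pi}\log\frac{\Lambda-C_0}{C_0+1}\ge2,\qquad\text{while}\qquad\psi_D(i)-\psi_D(0)\le1 .
$$
If $a\ge\Lambda$, then $\Psi(\Lambda)\le0=\Psi(i)$, and hence $\Omega\ge2/\Lambda^2$. By convexity of $g$, the domain $D$ is contained in the ellipse $E'$ with semi-axes $a$ and $1$. The kernel $\Re\frac1{a-q}$ is positive on $E'$, so \eqref{newton} and $\partial_x\Psi(a)>0$ give
$$
\Omega a\le\partial_x\psi_D(a)\le\partial_x\psi_{E'}(a)=\frac a{a+1}<1 .
$$
In all cases $a\le\Lambda^2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

It remains to prove point (3).

$\bullet$ {\it The local branches.} Let $n\ge4$ be even, and denote by $\varepsilon$ the parameter of the local branch at $Q_n$. By Theorem \ref{BT}(a) and \eqref{kernel}, we have in $C^2([-1,1])$, with $Q=Q(\varepsilon)$,
\begin{gather*}
X=(1+Q)^2\,\frac{1+t}2+O(\varepsilon),\qquad Y=(1-Q)^2\,\frac{1-t}2+O(\varepsilon),\\
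(1-Q)^2X+(1+Q)^2Y=(1-Q^2)^2+2\varepsilon(1-Q^2)\varrho+O(\varepsilon^2),
\end{gather*}
where $\varrho-T_{n/2}$ is affine in $t=\cos2\theta$. Therefore
\begin{equation}\label{curv}
X'Y''-Y'X''=\varepsilon(1-Q_n^2)\,T_{n/2}''(t)+O(\varepsilon^2).
\end{equation}
For $n=4$ we have $T_2''=4$. For $n\ge6$ the polynomial $T''_{n/2}$ changes sign in $(-1,1)$.

$\bullet$ {\it Propagation of convexity.} Let $m=4$ and consider the open condition
\begin{equation}\label{cone}
Y'<0,\qquad X'Y''-Y'X''>0\qquad\text{on }[-1,1].
\end{equation}
Since $X'+Y'>0$ by Lemma \ref{mono}, it implies that $D_s$ is a strict lens, with $Y=g(X)$. By \eqref{curv} it holds for small $s>0$. Suppose that it fails for the first time at $s_1>0$.

At $s_1$ we have $Y'\le0<X'+Y'$. So $X'>0$ and $Y=g(X)$, with $g'>-1$ and $g''\ge0$. Moreover $Y'(1)<0$ because $\Phi'(1)\ne0$, and convexity gives $g'<0$. Thus $D_{s_1}$ is a lens which is not strict, and it is an ellipse by Proposition \ref{rigid}. A noncircular V-state determines its angular velocity, so $\gamma(s_1)=(Q,0)$ with $0<Q<1$.

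This point is a limit of nontrivial zeros of $F$. By Proposition \ref{spec}(2), $Q=Q_n$ for some even $n\ge4$. For $s$ slightly smaller than $s_1$, $\gamma(s)$ lies on the local branch at $Q_n$, with a parameter $\varepsilon(s)\ne0$ tending to zero. Comparing \eqref{curv} with \eqref{cone}, we get $n=4$ and $\varepsilon(s)>0$. In other words $\gamma(s)=\gamma(\varepsilon(s))$. By Theorem \ref{BT}(d), $\gamma$ has a period $T\in(0,s_1)$. Then $D_T=\mathcal E_{Q_4}$, which contradicts \eqref{cone}.

So $D_s$ is a strict lens for all $s>0$. In particular the curve is not periodic.

$\bullet$ {\it The limit.} Let $s_n\to+\infty$. We have $B_{b_n}\subset D_{s_n}$ and $a_n\ge1$, so the areas are bounded below by Proposition \ref{aspect}. By Theorem \ref{global}, Proposition \ref{limit} applies and provides a limiting V-state $D$ with $b>0$. The functions $g_{s_n}$, extended by zero, are nonincreasing and $1$-Lipschitz. Along a subsequence they converge uniformly to a function $g$, and
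$$
\partial D=\{|x|\le a,\ y^2=g(x^2)\}.
$$
If $g$ vanished before $a^2$, then $\partial D$ would contain a segment of the real axis. On it $\partial_x\Psi=0$, and $\partial_y\Psi=0$ by symmetry, whereas $\partial D$ has only finitely many critical points. So $\partial D$ is a Jordan curve, which meets the axes only at $\pm a$ and $\pm ib$.

A Jordan curve has no cross. By Proposition \ref{limit} and symmetry, the singular set is exactly $\{-a,a\}$, and these points are corners with interior angle $\frac\pi2$.

Finally, $\Omega\ne\frac12$, since otherwise $\Psi$ would be harmonic in $D$ and hence zero there. And $\Omega\ne0$, since otherwise $\Psi$ would be positive outside $\overline D$ by the maximum principle, while by \eqref{exp} it is negative just to the right of $a$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
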